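\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\re}{\mathrm{Re}}

\title{On a conjecture of Langlands for $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Meromorphic continuation and the expected functional equation are proved for $L(s,\pi,\rho)$, where $\rho$ is an arbitrary algebraic representation of $\GL_n(\C)$ and $\pi$ is a conjugate self-dual, regular algebraic cuspidal representation of $\GL(n)$ over a CM field whose weight avoids finitely many explicit hyperplanes.
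\end{abstract}

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Langlands conjectured that the Euler product $L(s,\pi,\rho)$ attached to an automorphic representation $\pi$ and a representation $\rho$ of the dual group is meromorphic and has a functional equation. The $\rho$-Fourier transforms of Braverman--Kazhdan \cite{BK00} were introduced in order to prove this by a Poisson summation formula.

The finite field model of their program is now understood. Acyclicity of $\gamma$-sheaves was obtained by Cheng--Ng\^o \cite{CN} for $\GL(n)$ and arbitrary $\rho$, and for other groups by Chen \cite{Che} and Bezrukavnikov--Deshpande \cite{BD}. For recent progress over local fields see \cite{LN,HY}, and for function fields see \cite{L14}.

Over number fields, integral representations and the Langlands--Shahidi method reach a short list of $\rho$. If $\pi$ has a polarized Galois representation $r$, potential automorphy \cite{BLGGT,PT} reaches those $\rho$ for which $\rho\circ r$ has distinct Hodge--Tate numbers. For $n=2$ this covers all irreducible $\rho$. For a given $\pi$ with $n\geq3$ it covers only finitely many up to twist.

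We treat arbitrary $\rho$, for conjugate self-dual $\pi$ of generic algebraic weight (Theorem \ref{main}). The main tool is a converse theorem in which one twists only by cusp forms on $\SO(2N+1)$ with a fixed discrete series component at infinity (Theorem \ref{converse}). The twisted functional equations are rewritten as a Poisson formula of Braverman--Kazhdan type between two Poincar\'e series. Inside this formula we isolate the mirabolic series used in the converse theorems of Cogdell--Piatetski-Shapiro \cite{CPS}. The twisting forms have Galois representations, so the hypotheses can be checked by automorphy lifting. For this we adapt the arguments of \cite{BLGGT}, including Harris' tensor product trick. The idea of carrying a tensor factor along a chain of congruences appears in \cite{ADP}.

Our result is weaker than the full conjectures of \cite{BK00}: we do not control the poles of $L(s,\pi,\rho)$, and we do not treat non-algebraic $\pi$.

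\paragraph*{Conventions}
An isobaric representation is a sum of unitary cuspidal representations of general linear groups. Local factors are defined through the local Langlands correspondence. At a finite place $\gamma$-factors depend only on the semisimplified parameter, that is, on the representation of the Weil group. For Galois representations we use the terminology of \cite{BLGGT}. In particular ``automorphic'' means attached to a regular algebraic polarized cuspidal representation. Such a cuspidal representation is tempered up to twist and satisfies local-global compatibility \cite[Theorem 2.1.1]{BLGGT}.

\tableofcontents

\section{Langlands' $L$-functions}

Let $E$ be a number field and $\pi$ a unitary cuspidal representation of $\GL_n(\A_E)$, with local parameters $\phi_u$. Let $\rho$ be an algebraic representation of $\GL_n(\C)$ and $\chi$ a unitary Hecke character. For a large finite set of places $S$ put
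$$L^S(s,\pi,\rho,\chi)=\prod_{u\notin S}L(s,(\rho\circ\phi_u)\otimes\chi_u).$$

\begin{conjecture}\label{conj}
This product extends meromorphically to $\C$, and
$$L^S(s,\pi,\rho,\chi)=\prod_{u\in S}\gamma(s,(\rho\circ\phi_u)\otimes\chi_u,\psi_u)\cdot L^S(1-s,\pi,\rho^\vee,\chi^{-1}).$$
\end{conjecture}

Now let $E$ be an imaginary CM field, and let $\pi$ be conjugate self-dual and regular algebraic. At an infinite place $u$ we have $\phi_u=\bigoplus_i(z/\bar z)^{a_{u,i}}$ with distinct $a_{u,i}\in\Z+\frac{n-1}2$. We say that $\pi$ has \emph{generic weight} if for every $u$ and $k$ the sums $\sum_{i\in I}a_{u,i}$ over the subsets $I$ of size $k$ are distinct. For $n\leq3$ this is automatic.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds for all $\rho$ and $\chi$ if $E$ is an imaginary CM field and $\pi$ is conjugate self-dual, regular algebraic and of generic weight.
\end{theorem}

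\begin{corollary}\label{dense}
Suppose in addition that the Zariski closure of the image of an $\ell$-adic representation attached to $\pi$ contains $\mathrm{SL}(n)$. Then every nonempty open set of conjugacy classes of $\mathrm{PU}(n)$ contains the Satake class of $\pi_u$ for a set of places $u$ of positive lower Dirichlet density.
\end{corollary}

\section{Poincar\'e series on odd orthogonal groups}

Let $F$ be totally real, with adeles $\A$ and standard additive character $\psi$, and let $N\geq3$ be odd. Let $V=F^N$ and let $G$ be the special orthogonal group of the split quadratic space $V\oplus Fe_0\oplus V^*$. Let $TU$ be its standard Borel subgroup, with modulus $\delta$. Let $P$ be the stabilizer of $V$, with Levi factor $\GL(N)$. For $x\in V$ let $u(x)$ be the standard element of the unipotent radical of $P$ with $u(x)e_0=e_0+x$. Thus $Ue_0=Pe_0=e_0+V$. The standard generic character of $U$ is also written $\psi$, so that $\psi(u(x))=\psi(x_N)$. Fix an integral involution $\omega\in G$ with $\omega e_0=-e_0$.

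Let $S$ be a finite set of places containing the infinite places, the places above $2$ and the ramified places. Let $S_u$ be a finite set disjoint from $S$. For $v\in S$ fix a generic representation $\tau_v$ of $G(F_v)$, supercuspidal if $v$ is finite and in the discrete series if $v$ is real. Let $\mathfrak F$ be the set of globally generic cuspidal representations $\Pi$ of $G(\A)$ which are unramified at $S_u$ and satisfy $\Pi_v\simeq\tau_v$ for $v\in S$.

\begin{theorem}\label{converse}
There is a number $c(N)$, depending only on $N$, with the following property. Suppose that the Harish-Chandra parameters of the real $\tau_v$ have distance at least $c(N)$ from the walls, and that all $\Pi\in\mathfrak F$ are tempered. Let $\Sigma=(\Sigma_v)_{v\notin S}$ be a family of conjugacy classes in $\mathrm U(N)$, and let $\gamma_1,\gamma_2$ be nonzero entire functions of order at most one.

Assume that for every $\Pi\in\mathfrak F$, and every finite $S'\supset S$ outside which $\Pi$ is unramified, the functions $L^{S'}(s,\Pi\times\Sigma)$ and $L^{S'}(s,\Pi\times\Sigma^\vee)$ are entire of order at most one, and
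$$L^{S'}(s,\Pi\times\Sigma)=\frac{\gamma_1(s)}{\gamma_2(s)}\prod_{v\in S'-S}\gamma(s,\Pi_v\times\Sigma_v,\psi_v)\cdot L^{S'}(1-s,\Pi\times\Sigma^\vee).$$
Then some isobaric representation of $\GL_N(\A)$ has Satake class $\Sigma_v$ for almost all $v$.
\end{theorem}

The proof ends in Section \ref{proofconverse}. Until then $C$ denotes positive constants which depend \emph{only on $N$}. Implied constants may depend on all fixed data.

Let $v\notin S$, let $\Pi_v$ be generic and tempered, and let $W$ be a Whittaker function of $\Pi_v$ fixed by the stabilizer $\SO_{2N}(\OO_v)$ of $e_0$ in $G(\OO_v)$. With $\chi_\lambda$ the character of $\GL_N(\C)$ of highest weight $\lambda$, put
$$Z(s,W,\Sigma_v)=L(2s,\wedge^2\Sigma_v)\sum_{\lambda_1\geq\dots\geq\lambda_N}W(\varpi^\lambda)\,\delta^{-1/2}(\varpi^\lambda)\,\chi_\lambda(\Sigma_v)\,q_v^{-s\sum\lambda_i}.$$
By temperedness this converges for $\re(s)>0$. It is the Rankin--Selberg integral for $\SO(2N+1)\times\GL(N)$ evaluated on a spherical section. It equals $L(s,\Pi_v\times\Sigma_v)$ if $W$ is spherical and $W(1)=1$. The local functional equation reads
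\begin{equation}\label{localFE}
Z(1-s,W(\,\cdot\,\omega),\Sigma_v^\vee)=\gamma(s,\Pi_v\times\Sigma_v,\psi_v)\,Z(s,W,\Sigma_v).
\end{equation}
See \cite{Sou,JS,Kap}, and \cite{YC} for a summary. The element $\omega$ occurs because for odd $N$ the intertwining operator exchanges the two Siegel parabolic subgroups of $\SO(2N)$. The scalar contributed by that operator does not depend on $\Pi_v$, so the spherical case fixes the normalization in \eqref{localFE}.

Put $S_1=S\cup S_u$, $\Sigma^+=\Sigma$ and $\Sigma^-=\Sigma^\vee$. For an ideal $\m$ prime to $S_1$ and $v\notin S$, let $\mathbf 1^\pm_v$ be the characteristic function of $\{k\in G(\OO_v): ke_0\equiv\pm e_0 \bmod\m\}$, and let
$$f^\pm_{v,s}(y)=\sum_{\lambda_1\geq\dots\geq\lambda_N}\delta^{-1/2}(\varpi^\lambda)\,\chi_\lambda(\Sigma^\pm_v)\,q_v^{-s\sum\lambda_i}\int_{U(F_v)}\mathbf 1_v^\pm(y^{-1}u\varpi^\lambda)\psi(u)\,du .$$
For each $y$ at most one term is nonzero. For $v\in S$ fix a Whittaker function $f_v$ of $\tau_v^\vee$ which is finite under a maximal compact subgroup and not identically zero on $T(F_v)$. Set
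$$f^\pm_{\m,s}=\prod_{v\in S}f_v\prod_{v\notin S}f^\pm_{v,s},\qquad \mathcal P^\pm_{\m,s}(g)=\sum_{\gamma\in U(F)\backslash G(F)}f^\pm_{\m,s}(\gamma g).$$

We use the usual norm $\|g\|$ on $G(\A)$. If $L$ is a rational subspace with Pl\"ucker vector $\omega_L$, put $H_g(L)=\prod_v\|g_v^{-1}\omega_L\|_v$ and $H=H_1$. Then $H\gg1$ and $\|g\|^{-C}\ll H_g/H\ll\|g\|^C$. Write $V_\gamma=\gamma^{-1}V$. If $\gamma g=utk$ is an Iwasawa decomposition, then $|\det(t|V)|\asymp H_g(V_\gamma)^{-1}$.

\begin{lemma}\label{tail}
Let $\re(s)=\sigma\geq4N$, and let $c(N)$ be large in terms of $N$ and $\sigma$. Then, uniformly in $\m$, $g$, $\mathrm{Im}(s)$ and $X>0$,
$$\sum_{\gamma:\ H_g(V_\gamma)\geq X}|f^\pm_{\m,s}(\gamma g)|\ll(\mathrm N\m\,\|g\|)^C\,X^{4N-\sigma}.$$
\end{lemma}

\begin{proof}
Let $v\notin S$ and $m=\mathrm{ord}_v\m$. The function $f^\pm_{v,s}$ is right invariant under the principal congruence subgroup of level $m$. So it vanishes at $u\varpi^\lambda k$ unless $\lambda_1\geq\dots\geq\lambda_N\geq-m$. For such $t=\varpi^\lambda$ it is bounded by
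$$\chi_\lambda(1)\,\delta^{1/2}(t)|\det t|^\sigma\leq q_v^{Cm}\,\delta(t)^2|\det t|^{\sigma-4N}.$$
Here we used that $\chi_\lambda(1)\leq N^{|\lambda|}$ and $\delta(t)\geq|\det t|^{2N}$ when $\lambda$ is a partition.

At finite $v\in S$ the function $f_v$ has compact support modulo $U(F_v)$. At a real place, for any given $B$ and all $M$,
$$f_v(utk)\ll_M\delta(t)^B\prod_{\alpha\text{ simple}}(1+|\alpha(t)|)^{-M}$$
as soon as the parameter of $\tau_v$ is far enough from the walls in terms of $N$ and $B$. This follows from the bounds of \cite{TV} on the exponents of discrete series and from \cite[15.2]{Wal}. We take $B$ large in terms of $\sigma$.

The simple roots identify $T$ with $\mathbb G_m^N$. Counting nonzero lattice points in each coordinate, we get
$$\sum_{\gamma\in T(F)}|f^\pm_{\m,s}(\gamma utk)|\ll\mathrm N\m^C\,|\det t|^{\sigma-4N}\,\delta(t)^2\prod_{\alpha\text{ simple}}|\alpha(t)|^{-1}.$$
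The Borel Eisenstein series formed with $\delta^2\prod|\alpha|^{-1}$ converges and is $O(\|g\|^C)$. The lemma follows.
\end{proof}

Thus $\mathcal P^\pm_{\m,s}$ is an automorphic form. It is $\tau_v^\vee$-isotypic for $v\in S$, hence cuspidal. Define entire functions by $a^+(s)=e^{s^2}\gamma_2(s)$ and $a^-(1-s)=e^{s^2}\gamma_1(s)$, and put $A^\pm(s)=a^\pm(s)L^S(2s,\wedge^2\Sigma^\pm)$ on the line $\re(s)=\sigma$.

\begin{proposition}\label{poisson}
For all $\m$, $g$ and $t>0$ we have
$$\int_{\re(s)=\sigma}A^+(s)\,t^{-s}\,\mathcal P^+_{\m,s}(g)\,ds=\int_{\re(s)=\sigma}A^-(s)\,t^{s-1}\,\mathcal P^-_{\m,s}(g)\,ds.$$
\end{proposition}

\begin{proof}
Both sides are cusp forms, so we may integrate against a factorizable vector in a cuspidal representation $\Pi$. Let $\prod W_v$ be its $\psi^{-1}$-Whittaker function and let $W_v'(y)=\int\mathbf 1_v^+(k)W_v(yk)\,dk$. Both integrals vanish unless $\Pi\in\mathfrak F$. In that case they unfold to Euler products whose factors at $S$ are the same constants. Since $\mathbf 1^-_v(k)=\mathbf 1^+_v(k\omega)$, the remaining integrands are, for $S'$ large,
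\begin{align*}
I^+(s)&=a^+(s)\,t^{-s}\,L^{S'}(s,\Pi\times\Sigma)\prod_{v\in S'-S}Z(s,W'_v,\Sigma_v),\\
I^-(s)&=a^-(s)\,t^{s-1}L^{S'}(s,\Pi\times\Sigma^\vee)\prod_{v\in S'-S}Z(s,W'_v(\,\cdot\,\omega),\Sigma^\vee_v).
\end{align*}
Both are holomorphic for $\re(s)>0$. The hypothesis and \eqref{localFE} give $I^+(s)=I^-(1-s)$. So they are entire and decay rapidly in vertical strips, and we shift the contour.
\end{proof}

\section{The mirabolic term}

The group $P$ acts on $e_0+V$ through $\GL(N)\ltimes V$, the mirabolic subgroup of $\GL(N+1)$. Let $g\in P(\A)$ have Levi component $h$, and write $ge_0=e_0+x$. Apply Proposition \ref{poisson} with $t=|\det h|$, and let $\Theta_\m(g)$ be the contribution of $\gamma\in U(F)\backslash P(F)$ to the left side.

Let $\xi_v^\circ$ be the normalized spherical Whittaker function on $\GL_N(F_v)$ attached to $\Sigma_v\otimes|\det|^{N/2-1}$. For $v\notin S$ the definition of $f_{v,s}^+$ and Shintani's formula give
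$$f^+_{v,s}(g_v)=|\det h_v|^s\,\xi_v^\circ(h_v)\int_{x_v+\m h_v\OO_v^N}\psi(z_N)\,dz.$$
Put $\alpha(y)=\int A^+(s)y^s\,ds$, a nonzero real analytic function of $y>0$. On $P(F_{S_1})$ define
$$W_1(p)=\alpha\big(|\det(p|V)|_S^{-1}\big)\prod_{v\in S}f_v(p_v)\prod_{v\in S_u}f^+_{v,0}(p_v).$$
This function is not zero. Let $\xi$ lie in the representation of $\GL_N(\A^{S_1})$ generated by $\xi^\circ=\prod\xi_v^\circ$, and let $\beta\in C_c^\infty(V(\A^{S_1}))$. Put
$$\Theta(\beta,\xi,p)=\sum_{\gamma\in(U\cap\GL_N)(F)\backslash\GL_N(F)}W_1(\gamma p)\,\xi(\gamma)\int_{V(\A^{S_1})}\beta(\gamma^{-1}z)\psi(z_N)\,dz.$$
With $\Lambda=\prod_{v\notin S_1}\OO_v^N$, the product formula gives
\begin{equation}\label{theta}
\Theta_\m(g)=\Theta(\mathbf 1_{x+\m h\Lambda},\,h\xi^\circ,\,g_{S_1}).
\end{equation}
Every $\Theta(\beta,\xi,p)$ is a finite linear combination of these expressions, so it converges. For $\gamma\in\GL_N(F)$ and $r\in V(F)$ we have
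\begin{equation}\label{invariance}
\Theta(\beta(\gamma^{-1}\cdot),\gamma\xi,\gamma p)=\Theta(\beta(\cdot-r),\xi,u(r)p)=\Theta(\beta,\xi,p).
\end{equation}
The Whittaker coefficient of a mirabolic series is the function being summed. Hence $\Theta$ is not identically zero.

The next proposition says that $\Theta$, as a distribution in $\beta$, is concentrated near rational points. Write $\mathrm{ht}(r)=\prod_v\max(1,|r|_v)$ for $r\in V(F)$.

\begin{proposition}\label{key}
One can choose $\varepsilon>0$, $\sigma$ and $c(N)$, depending only on $N$, so that the following holds. Fix $\xi$, a set $J$ of one or two places outside $S_1$, a function $\beta^J\in C_c^\infty(V(\A^{S_1\cup J}))$ and a compact subset of $V(F_J)$. Let $R$ be large, let $x$ lie in this compact set, and let $\|p\|\leq R^\varepsilon$. Suppose that no $r\in V(F)$ satisfies
\begin{equation}\label{approx}
\mathrm{ht}(r)\leq R^{1/100}\quad\text{and}\quad|x_w-r|_w\leq R^{-1/2}\ \text{ for all }w\in J.
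\end{equation}
Let $B$ be the ball defined by $|z_w-x_w|_w\leq1/R$ for $w\in J$. Then
$$\Theta(\mathbf 1_B\otimes\beta^J,\xi,p)\ll R^{-2N}.$$
\end{proposition}

We need two lemmas.

\begin{lemma}\label{heights}
For $g\in G(\A)$ and $\gamma\in G(F)$ we have
$$H_g(V\cap V_\gamma)^2\ll H_g(V)H_g(V_\gamma).$$
\end{lemma}

\begin{proof}
Let $L=V\cap V_\gamma$. Every isotropic vector orthogonal to $V_\gamma$ lies in $V_\gamma$. So the pairing between $V/L$ and $V_\gamma/L$ is perfect. Apply the product formula to its determinant, and bound the determinant at each place by Hadamard's inequality. Since $g_v$ preserves the form, this gives
$$1\ll\frac{H_g(V)}{H_g(L)}\cdot\frac{H_g(V_\gamma)}{H_g(L)}.\qedhere$$
\end{proof}

\begin{lemma}\label{hecke}
Fix $w\notin S_1$. Let $0\neq L\subsetneq V$ be a rational subspace, $h\in\GL_N(\A)$ and $X\geq1$. Then $\xi^\circ=\sum_ic_ih_i\xi^\circ$, where $h_i\in\mathrm{SL}_N(F_w)$, where the number of terms, the $|c_i|$ and the $\|h_i\|$ are $O(X^C)$, and where
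$$H_{hh_i}(L')\geq X\,H_h(L')\qquad\text{whenever }L\subset L'\subsetneq V.$$
\end{lemma}

\begin{proof}
Let $d=\dim L$. Choose $k\in\mathrm{SL}_N(\OO_w)$ such that $h_wk$ maps the span of $e_1,\dots,e_d$ onto $L(F_w)$. Let $a$ be the diagonal matrix with $d$ entries $\varpi^{N-d}$ followed by $N-d$ entries $\varpi^{-d}$. On Iwahori fixed vectors the Hecke operator $T_a$ satisfies $T_a^j=\sum_n na^j$. Here $n$ runs over $q_w^{jNd(N-d)}$ integral elements of the unipotent radical of block type $(d,N-d)$.

The space of Iwahori fixed vectors has dimension $N!$. The operator $T_a$ is invertible, and its eigenvalues have absolute value between $q_w^{-C}$ and $q_w^C$. By Cayley--Hamilton, $\xi^\circ$ is therefore a linear combination of the $T_a^{j'}\xi^\circ$ with $j\leq j'<j+N!$, with coefficients $O(q_w^{Cj})$.

Take $j$ minimal with $q_w^j\geq X$, and let the $h_i$ be the elements $kna^{j'}$. The vector $k^{-1}h_w^{-1}\omega_{L'}$ is divisible by $e_1\wedge\dots\wedge e_d$. So $n$ fixes it, and $a^{-j'}$ multiplies its norm by $q_w^{j'd(N-\dim L')}\geq X$.
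\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By linearity and \eqref{theta} it suffices to bound $\Theta_\m(g)$ in the following situation: $\mathrm N\m\ll R^2$ and $\|g\|\ll R^\varepsilon$, and for $w\in J$ we have $\|g_w\|\ll1$, $|\m|_w\ll1/R$ and $g_we_0=e_0+x_w+O(1/R)$. Let $h$ be the Levi component of $g$.

The affine spaces $\pm\gamma^{-1}(e_0+V)$ are rulings of the quadric $Ge_0$. Call a pair $(\gamma,\pm)$ \emph{near} if for each $w\in J$ its ruling has an $F_w$-point within $b/R$ of $e_0+x_w$, where $b$ is a large fixed constant. If $f^\pm_{\m,s}(\gamma g)\neq0$, then at each $w\in J$ there is $u\in U(F_w)$ with $g_w^{-1}\gamma^{-1}ue_0\equiv\pm e_0\bmod\m$. So only near pairs contribute to Proposition \ref{poisson}. The pairs $(\gamma,-)$ with $\gamma\in P(F)$ are not near.

Let $L(X)\subset V$ be the intersection of the spaces $V\cap V_\gamma$ over all near pairs with $H(V_\gamma)\leq X$. Suppose that $L(X)=0$. Each coset $P(F)\gamma$ involved has a representative whose entries have height $O(X^C)$. Nearness gives
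$$\gamma(e_0+x_w)\in\pm e_0+V(F_w)+O(X^C/R)\qquad(w\in J).$$
These are approximate affine equations for $x_w$, with rational coefficients independent of $w$, and their linear parts have common kernel $L(X)=0$. Select $N$ independent equations and solve them by Cramer's rule. The solution $r\in V(F)$ has $\mathrm{ht}(r)\ll X^C$ and $|x_w-r|_w\ll X^C/R$. Since \eqref{approx} has no solution, there is $\varepsilon_1>0$, depending only on $N$, such that $L(X)\neq0$ for $X\leq R^{\varepsilon_1}$.

Let $D$ be large in terms of $N$. Put $\varepsilon_0=\varepsilon_1D^{-N}$ and $X_i=R^{\varepsilon_0D^i}$ for $0\leq i\leq N$. The $N+1$ spaces $L(X_i)$ are nonzero and decreasing. So for some $X=X_i$ we have $L(X)=L(X^D)$. Call this space $L$. We choose $\varepsilon$ so small that the powers $\|g\|^C$ below are $O(X^{1/2})$.

Suppose that $L\neq V$. Apply Lemma \ref{hecke} at a place of $J$, and cut the coset of $\m h\Lambda$ in \eqref{theta} into cosets of $\m'hh_i\Lambda$. Here $\m'\subset\m$ has index $O(X^C)$ and is so small that $\m'\m^{-1}h_i^{\pm1}$ is integral. This writes $\Theta_\m(g)$ as a combination of $O(X^C)$ terms $\Theta_{\m'}(g')$ with coefficients $O(X^C)$. Each $g'$ has Levi component $hh_i$ and norm $O(X^C)$. By the choice of $\m'$, again only near pairs contribute to the Poisson formula for $(\m',g')$. If $L=V$, we simply keep $(\m',g')=(\m,g)$.

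We claim that $H_{g'}(V_\gamma)\gg X$ for every near pair with $\gamma\notin P(F)$. If $H(V_\gamma)>X^D$, this holds because $D$ is large. Otherwise $L\subset V\cap V_\gamma\subsetneq V$. Then Lemma \ref{hecke} gives $H_{g'}(V\cap V_\gamma)\gg X\|g\|^{-C}$, while $H_{g'}(V)=H_g(V)\ll\|g\|^C$. The claim follows from Lemma \ref{heights}.

Proposition \ref{poisson} with $t=|\det h|$ and Lemma \ref{tail} now give
$$\Theta_\m(g)\ll R^C\,\|g\|^{C\sigma}X^{-\sigma}\ll R^{C-\varepsilon_0\sigma/2}.$$
The exponents $C$ do not depend on $\sigma$. Choose $\sigma$ so that the last bound is at most $R^{-2N}$, and then choose $c(N)$ as in Lemma \ref{tail}.
\end{proof}

\section{Proof of Theorem \ref{converse}}\label{proofconverse}

Fix $w\notin S_1$, and put $q=q_w$ and $B_m(r)=r+\varpi^m\OO_w^N$. For given $\beta^w,\xi,p$ write $\Theta(B)=\Theta(\mathbf 1_B\otimes\beta^w,\xi,p)$. All balls below lie in a fixed compact subset of $V(F_w)$. Distinct rational points satisfy
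\begin{equation}\label{liouville}
|r-r'|_w\gg\mathrm{ht}(r)^{-1}\mathrm{ht}(r')^{-1}.
\end{equation}

Let $m$ be large, $\mathrm{ht}(r)\leq q^{m/10}$ and $\|p\|\leq q^{\varepsilon m}$. Cut the shell $B_m(r)-B_{m+1}(r)$ into at most $q^{2Nm}$ balls of radius $q^{-3m}$. By \eqref{liouville}, Proposition \ref{key} applies to each of them with $R=q^{3m}$. Hence the limit
$$\Lambda_r(\beta^w,\xi,p)=\lim_{m\to\infty}\Theta(B_m(r))$$
exists, and in the stated range
\begin{equation}\label{rate}
\Theta(B_m(r))=\Lambda_r(\beta^w,\xi,p)+O(q^{-4Nm}).
\end{equation}
In particular $\Lambda_0$ is continuous in $p$. Taking $q^m$ of size $\|p\|^{1/\varepsilon}$ and using Lemma \ref{tail}, we see that it grows at most polynomially in $\|p\|$.

We show that $\Lambda_0$ is not identically zero. Let $B$ be a fixed ball and $R=q^{2m}$. There are $O(R^{(N+1)/100})$ rational points $r\in B$ of height at most $R^{1/100}$, and the balls $B_m(r)$ around them are disjoint. The rest of $B$ is a union of $O(R^N)$ balls to which Proposition \ref{key} applies. By \eqref{rate},
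$$\Theta(B)=\lim_{R\to\infty}\ \sum_{r\in B,\ \mathrm{ht}(r)\leq R^{1/100}}\Lambda_r(\beta^w,\xi,p).$$
By \eqref{invariance} each $\Lambda_r$ is a translate of $\Lambda_0$. Since $\Theta\neq0$, we get $\Lambda_0\neq0$.

Next suppose that $\beta^w$ is a pure tensor whose factor $\beta_{w'}$ vanishes at $0$. Take $J=\{w,w'\}$ and $R=q^m$, and cut the support of $\beta_{w'}$ into $O(R^N)$ balls of radius $1/R$. With $x_w=0$, the conditions \eqref{approx} at $w$ force $r=0$, and $r=0$ fails the condition at $w'$. So $\Theta(B_m(0))\ll R^{-N}$ and $\Lambda_0(\beta^w,\xi,p)=0$. It follows that
$$\Lambda_0(\beta^w,\xi,p)=\beta^w(0)\,\Lambda'(\xi,p)$$
for a nonzero function $\Lambda'$, linear in $\xi$.

Let $\gamma\in\GL_N(F)$. The sets $\gamma B_m(0)$ and $B_m(0)$ differ inside a bounded number of the shells considered above, so they give the same limit. By \eqref{invariance}, $\Lambda'(\gamma\xi,\gamma p)=\Lambda'(\xi,p)$. Therefore, for suitable $p_0$,
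$$\Phi(h)=|\det h|^{1-N/2}\,\Lambda'(h^{S_1}\xi^\circ,h_{S_1}p_0)$$
is a nonzero continuous function of moderate growth on $\GL_N(F)\backslash\GL_N(\A)$. It is right invariant under an open subgroup of the finite adelic points, and it is a Hecke eigenfunction with eigenvalue $\Sigma_v$ at each $v\notin S_1$.

We do not know that $\Phi$ is an automorphic form, so one more step is needed. By Langlands' lemma \cite[Theorem 4]{HC}, a function of moderate growth whose constant terms are all orthogonal to cusp forms is zero. So, after a right translation at $S_1$, there are a parabolic subgroup $Q$ with Levi factor $M$ and a vector $\varphi$ in a cuspidal representation $\sigma_M$ of $M$, spherical outside $S_1$, such that
$$\eta(a)=\int_{M(F)\backslash M(\A)^1}\Phi_Q(am)\overline{\varphi(m)}\,dm$$
is a nonzero function on the connected split center $A_M\simeq\mathbb R^k$.

Through the Satake transform, the Hecke equations at $v$ become linear difference equations for $\eta$, with constant coefficients, along a lattice $\Gamma_v\subset A_M$. Their common continuous solutions form a nonzero closed translation invariant space. The algebra $\C[\Gamma_v]$ is finite over the Hecke algebra, so it acts on this space through a finite dimensional quotient. Hence some solution is an eigenfunction of $\Gamma_v$, for one chosen $v$. A nonzero Fourier component of it is a solution of the form $a\mapsto a^z$. The isobaric sum given by the corresponding twist of $\sigma_M$ has Satake classes $\Sigma_v$ for $v\notin S_1$. Its constituents are unitary because the $\Sigma_v$ are. \qed

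\section{Proof of Theorem \ref{main}}

We first fix the $\tau_v$, in terms of an integer $c$. At a real place let $\tau_v$ be the generic discrete series with parameter $\bigoplus_{j=1}^N\Ind\,(z/\bar z)^{cj+1/2}$. At a finite place, take a tame character of the unramified extension of degree $2N$ which has order $q_v^N+1$ on the units and the value $-1$ at $\varpi_v$. It induces an irreducible symplectic parameter, and we let $\tau_v$ be the corresponding generic supercuspidal representation \cite{JS}.

By \cite{CKPSS,JS}, every $\Pi\in\mathfrak F$ transfers to a self-dual automorphic representation of $\GL(2N)$, compatibly with parameters at all places. With our choices the transfer is cuspidal and regular algebraic. Hence $\Pi$ is tempered.

\begin{proposition}\label{galois}
Let $E$ be an imaginary CM field with maximal totally real subfield $F$. Let $\mathcal R_1,\dots,\mathcal R_m$ be pure, regular, totally odd polarized weakly compatible systems over $E$, each irreducible above a set of primes of positive density. Fix $N_0$ and a sufficiently large $c$. Then there are a finite totally real Galois extension $F'/F$ and disjoint finite sets of primes $S_r,S_u$ with the following properties.
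\begin{enumerate}
\item The $\mathcal R_j$ have unipotent ramification over $E'=EF'$. The primes of $S_u$ are odd, and unramified in $E'$ and in the $\mathcal R_j$.
\item Let $F\subset F_0\subset F'$ with $F'/F_0$ solvable, and put $E_0=EF_0$. Then $\mathcal R_j$ is automorphic over $E_0$. So is $\mathcal R_j\otimes r(\Pi)$, for every $N\leq N_0$ and every self-dual cuspidal representation $\Pi$ of $\GL_{2N}(\A_{F_0})$ which is unramified above $S_u$ and has the parameter of $\tau_v$ at infinity and above $S_r$.
\end{enumerate}
\end{proposition}

\begin{proof}
This is proved in Appendix \ref{appendix}.
\end{proof}

The following lemma is a standard use of $\gamma$-factors.

\begin{lemma}\label{compat}
Let $A,A',Y$ be isobaric representations over an imaginary CM field, with $A$ and $A'$ tempered at infinity. Suppose that $Y_u$ and $A_u\otimes A'_u$ have the same parameter for almost all $u$. Then this holds at all infinite places. It also holds, after semisimplification, at each finite place where the semisimplified parameter of $A_u\otimes A'_u$ is a sum of characters.
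\end{lemma}

\begin{proof}
Let $d_u$ be the difference of the two semisimplified parameters. Dividing the functional equations of $L(s,Y\otimes\chi)$ and $L(s,A\times A'\otimes\chi)$ gives $\prod_u\gamma(s,d_u\otimes\chi_u,\psi_u)=1$ for every Hecke character $\chi$.

Fix a finite place $u$, and take $\chi$ highly ramified at the other finite places in this finite product. The divisor of the factor at $u$ is vertically periodic, while the archimedean divisor lies on finitely many horizontal lines. So both are zero. This means that the unramified part of $d_u\otimes\chi_u$ is invariant under twisting by $|\cdot|$, hence is zero. Thus no character occurs in $d_u$, and comparing dimensions gives the last assertion.

At a complex place $u$ let $\chi_u=(z/|z|)^{a_u}$. A character $(z/|z|)^m|z|_\C^\nu$ in $d_u$ contributes the two zeros $-\nu\pm(m+a_u)/2$ to the rational function $\gamma(s+1)/\gamma(s)$. Let the $a_u$ grow at different rates. We find that the two parameters at $u$ have the same multiset of numbers $m/2-\nu$. For $A_u\otimes A'_u$ all $\nu$ are imaginary. For the unitary generic representation $Y_u$ we have $|\re(\nu)|<1/2$. So the parameters agree.
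\end{proof}

We keep the notation of Proposition \ref{galois}, with $c$ so large that Theorem \ref{converse} applies for all odd $N$ with $3\leq N\leq N_0$. This is possible because $c(N)$ does not depend on the field. Let $\sigma_j$ be the unitary cuspidal representation over $E_0$ attached to $\mathcal R_j$.

\begin{proposition}\label{tensor}
Let $y=\sigma_{j_1}\otimes\dots\otimes\sigma_{j_k}$ be a formal tensor product with $2\dim y+1\leq N_0$. Then there is an isobaric representation $Y$ over $E_0$ whose parameter is $y_u$ for almost all $u$. If $F'/F_0$ is nilpotent, the semisimplified parameters agree at every place.
\end{proposition}

\begin{proof}
Argue by induction on $k$, and write $y=A\otimes\sigma$ with $A$ isobaric and $\sigma=\sigma_{j_k}$. By Lemma \ref{compat}, applied at the earlier steps, $A$ is tempered at infinity, and it is unramified and tempered above $S_u$.

Let $\chi$ be a unitary Hecke character of $E_0$, unramified at all finite places. We apply Theorem \ref{converse} over $F_0$ to
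$$\Sigma=\Ind_{E_0}^{F_0}(y\otimes\chi)\oplus1,\qquad N=2\dim y+1,$$
with $S$ large, containing the places above $S_r$ and none above $S_u$. For $\Pi\in\mathfrak F$, Proposition \ref{galois} provides a cuspidal representation $\sigma\boxtimes\Pi_{E_0}$ with the expected parameter at every place. We have
$$L^{S'}(s,\Pi\times\Sigma)=L^{S'}\big(s,(A\otimes\chi)\times(\sigma\boxtimes\Pi_{E_0})\big)\,L^{S'}(s,\Pi).$$
By Rankin--Selberg theory this is entire of order at most one, because $\sigma\boxtimes\Pi_{E_0}$ has larger rank than $A$. It has a functional equation whose factors at $S$ depend on $\Pi$ only through the $\tau_v$. So $\Sigma$ comes from an isobaric representation $Z$.

If $\eta$ is the quadratic character of $E_0/F_0$, then $(Z\otimes\eta)\boxplus1=Z\boxplus\eta$. Hence $1$ is a constituent of $Z$. Remove it, base change to $E_0$ and twist by $\chi^{-1}$. The result is an isobaric representation with parameters $y+\vartheta y^c$ almost everywhere, where $\vartheta=\chi^c/\chi$.

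Choose $\chi$ of infinity type $(z/|z|)^{a_u}$, where the $a_u$ are distinct powers of $2$ times a sufficiently divisible integer. If $u$ is a finite place split over $F_0$, then some valuation of the algebraic number $\vartheta(u)$ is a nonzero multiple of a nonempty signed sum of the $a_u$. So $\vartheta(u)$ is not a root of unity. Using the powers $\chi^j$ we obtain isobaric representations $B_j$ with parameters $y+\vartheta^jy^c$.

We now work in the free abelian group on cuspidal representations, whose basis is permuted freely by the powers of $\vartheta$. By strong multiplicity one,
$$B_j=B_0+(1+\vartheta+\dots+\vartheta^{j-1})(B_1-B_0).$$
The $B_j$ have bounded length. So the coefficients of $B_1-B_0$ have sum zero on each orbit, that is, $B_1-B_0=(\vartheta-1)Y'$. Put $Y=B_0-Y'$. Then $B_j=Y+\vartheta^jY'$, and taking $j$ large shows that $Y$ and $Y'$ are effective.

At almost all split places, $\vartheta(u)-1$ is not a zero divisor in the group ring $\Z[\C^\times]$. Hence $Y'_u=y^c_u$ and $Y_u=y_u$ there. Split places have density one and all our parameters are unitary, so $Y'=Y^c$ by the orthogonality relations of Jacquet--Shalika. At almost all inert places $B_0=Y+Y^c$ then gives $2Y_u=2y_u$. This proves the first assertion.

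Let $F'/F_0$ be nilpotent, let $u$ be a finite place and let $w$ lie in its Weil group. Let $E_1\subset E'$ be the field fixed by $w$. It is reached from $E_0$ by a tower of cyclic extensions, so all our representations have base changes to $E_1$, compatibly with parameters \cite{AC}. At the relevant place of $E_1$ the Weil group contains $w$, and it is abelian modulo the inertia group of $E'$. Thus the semisimplified parameters of the $\sigma_j$ are sums of characters there. Lemma \ref{compat}, applied to each partial product, shows that $Y_u$ and $y_u$ have the same trace at $w$. The infinite places are covered directly by Lemma \ref{compat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal R$ be the compatible system of $\pi$. The systems $\wedge^k\mathcal R$ are pure and totally odd polarized. They are regular because the weight is generic. By \cite[Theorems 1.7 and 2.1]{PT} they are direct sums of systems $\mathcal R_j$ as in Proposition \ref{galois}.

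The representation ring of $\GL_n(\C)$ is $\Z[\wedge^1,\dots,\wedge^n,\det^{-1}]$. Hence $\rho\circ\mathcal R$ is an integral combination of tensor products of the $\mathcal R_j$, twisted by a power of $\det\mathcal R$. Choose $N_0$ larger than twice the dimension of each product, and take $F'$ from Proposition \ref{galois}.

By Proposition \ref{tensor}, over each $E_0$ with $E'/E_0$ nilpotent, the restriction of $\rho\circ\phi_u$ agrees at every place, after semisimplification, with one virtual automorphic representation. So the $L$-functions of its twists by Hecke characters of $E_0$ are meromorphic and satisfy the expected functional equation. By Brauer's theorem, the trivial character of $\mathrm{Gal}(E'/E)$ is an integral combination of characters induced from one dimensional characters of nilpotent subgroups. The theorem follows from the inductivity of $L$-functions and of global $\varepsilon$-factors.
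\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
For a representation $\rho$ of $\mathrm{PU}(n)$, the Dirichlet mean of its character over the Satake classes is the integer $-\mathrm{ord}_{s=1}L^S(s,\pi,\rho,1)$. So the Satake classes have a limiting distribution $\mu$, which we view as a Weyl invariant measure on the maximal torus. Its Fourier coefficients are bounded and lie in $\frac1{n!}\Z$, so they take finitely many values. By the idempotent theorem \cite[Chapter 3]{Rud}, $\mu$ is the sum of $f\,dt$, with $f$ a trigonometric polynomial, and a measure carried by finitely many proper closed subgroups. It suffices to prove that $f\neq0$.

If $f=0$, some nonzero virtual character $\rho$ vanishes on the support of $\mu$. Over the field $E'$ constructed above, $\rho$ corresponds to a virtual automorphic representation whose Hecke eigenvalues have mean square zero. This virtual representation is zero by Jacquet--Shalika. So $\rho$ vanishes at almost all Frobenius elements over $E'$, which contradicts Zariski density.
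\end{proof}

We do not prove that $\mu$ is the Sato--Tate measure.

\appendix

\section{Potential automorphy with a variable tensor factor}\label{appendix}

This appendix contains the proof of Proposition \ref{galois}. The field $F'$ has to work for infinitely many $\Pi$ at once. It will be ramified at one of the primes $\ell$ used for congruences, and there $r(\Pi)$ is not known to be potentially diagonalizable. At that prime we can therefore use only a minimal lifting theorem, and we have to control the ramification of a Dwork motive everywhere.

We use the following results of \cite{BLGGT}. Let $r,r'$ be congruent, regular, totally odd polarized $\ell$-adic representations over an imaginary CM field $L$, with $r$ automorphic. Suppose that $\ell\geq2(\dim r+1)$, that $\zeta_\ell\notin L$, and that $\bar r$ is irreducible over $L(\zeta_\ell)$. Then $r'$ is automorphic in each of two cases:
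\begin{enumerate}
\item[(a)] $r$ and $r'$ are potentially diagonalizable above $\ell$ (Theorem 4.2.1);
\item[(b)] they are crystalline above $\ell$, and $r\sim r'$ at every finite place (Theorem 2.3.1).
\end{enumerate}
Here $\sim$ means lying on a common irreducible component of the local lifting ring, which is the crystalline one above $\ell$. Both $\sim$ and potential diagonalizability are compatible with tensor products, and Fontaine--Laffaille representations are potentially diagonalizable (\S\S1.3--1.4). Automorphy is unaffected by twisting, by solvable base change preserving irreducibility, and by removing a solvable induction (\S2.2). In particular (a) and (b) can be used over totally real fields.

\begin{lemma}\label{harris}
Let $r_1,r_2,s$ be totally odd polarized $\ell$-adic representations over $L$. Suppose that $r_1,r_2$ have dimension $d$, the same multiplier and the same reduction, and that:
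\begin{enumerate}
\item $\ell\geq2(d^2\dim s+1)$, $\zeta_\ell\notin L$, and $\bar r_1\otimes\bar s$ is irreducible over $L(\zeta_\ell)$;
\item above $\ell$, the $r_i$ are potentially diagonalizable, $s$ is potentially crystalline, and $r_1\otimes r_2\otimes s$ is regular;
\item at all other finite places $r_1$ and $r_2$ have conjugate monodromy operators.
\end{enumerate}
If $r_1\otimes s$ is automorphic, then so is $r_2\otimes s$.
\end{lemma}

\begin{proof}
At $v\nmid\ell$ we have $r_1\sim r_2$ after a finite extension. Indeed, after an extension $r_i$ is given by logarithms $(X_i,N_i)$ of Frobenius and of a generator of tame inertia, with $[X_i,N_i]=(\log q_v)N_i$. A product of elementary matrices conjugates $N_1$ to $N_2$, and the possible $X$ for a given $N$ form an affine space. So the two pairs lie in one family over a polydisc. A further extension multiplies $X$ and $N$ by highly divisible integers, which makes the whole family integral and residually trivial.

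After a solvable base change, disjoint from the field cut out by the residual representations, we may thus assume that $r_1\sim r_2$ away from $\ell$. We may also assume that above $\ell$ the $r_i$ are diagonalizable and residually trivial, and that $s$ is crystalline.

We now use Harris' trick. After another such base change, the construction in the proof of \cite[Proposition 4.1.1]{BLGGT} gives congruent characters $\theta_1,\theta_2$ of a cyclic CM extension of degree $d$, with $\Ind\,\theta_i$ polarized. They satisfy $\Ind\,\theta_i\sim r_i$ above $\ell$ and $\Ind\,\theta_1\sim\Ind\,\theta_2$ elsewhere. Taking the extension disjoint from the field cut out by $\bar r_1\otimes\bar s$, we keep $\bar r_1\otimes\bar s\otimes\Ind\,\bar\theta_1$ irreducible over $L(\zeta_\ell)$. The representation $r_1\otimes\Ind\,\theta_2\otimes s$ is automorphic by cyclic base change and induction. By (b) so is $r_2\otimes\Ind\,\theta_1\otimes s$. Removing the induction, the twist and the base changes proves the lemma.
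\end{proof}

\begin{proof}[Proof of Proposition \ref{galois}]
We describe the construction for one system. For several systems, each choice is made for all of them before the next choice, and the final fields are composed. Auxiliary primes are distinct, large in terms of $N_0$ and $c$, and unramified in the earlier data.

Twist the system by an algebraic character and induce it to $F$, so as to get a regular symplectic system $R$ of even rank $d$ with multiplier $\epsilon^{1-d}$; see \cite[Lemma A.2.5 and the proof of Proposition 3.3.1]{BLGGT}. Let $D$ exceed $d$ and all differences between Hodge--Tate numbers of $R$. We require $c>(d+1)D$. By \cite[Proposition 5.3.2]{BLGGT} there is a prime $\ell_0$ such that $\bar R_{\ell_0}$ is irreducible over $F(\zeta_{\ell_0})$. Choose a solvable totally real extension $F_1/F$, unramified at $\ell_0$ and preserving this irreducibility, such that $\bar R_{\ell_0}$ is unramified over $F_1$ away from $\ell_0$ and the given system has unipotent ramification over $EF_1$.

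\emph{Step 1: change of level.} Choose primes $w_1,w_2$ which split completely in the extension of $F_1(\zeta_{\ell_0})$ cut out by $\bar R_{\ell_0}$. Above them the trivial residual representation has pure symplectic lifts with regular monodromy and with monodromy of rank one; both are built from a Tate curve. There is a symplectic lift $R'$ of $\bar R_{\ell_0}$ over $F_1$, with the multiplier and weights of $R$, which is crystalline above $\ell_0$, unramified outside $\ell_0w_1w_2$, and has regular monodromy above $w_1$ and monodromy of rank one above $w_2$.

This is the symplectic form of \cite[Theorem 4.3.1]{BLGGT}, obtained as in \cite[Theorem 2.1]{BCG}. The symplectic deformation ring with the chosen local components has dimension at least one by \cite{BG}. By \cite[Lemma 1.2.3]{BLGGT} it is finite over the polarized deformation ring of a quadratic CM extension, which is finite over $\Z_{\ell_0}$ by the proof of \cite[Theorem 4.3.1]{BLGGT}. So it has a point in characteristic zero. This point belongs to a strictly pure compatible system \cite[Theorem 5.5.1]{BLGGT}, and hence has the generic monodromy of each chosen component.

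We write $R'$ also for this system. Because of the regular monodromy, its members away from $w_1$ are irreducible and symplectic. Choose a prime $\ell$ such that $R'_\ell$ is Fontaine--Laffaille and $\bar R'_\ell$ is irreducible over $F_1(\zeta_\ell)$.

\emph{Step 2: the Dwork family.} We recall the objects in the proof of \cite[Theorem 3.1.2]{BLGGT}, which rests on \cite[\S\S4--6]{BLGHT}. There is an odd integer $M$, prime to the earlier data, and a family of symplectic compatible systems $\mathcal V_t$ over $F_2=F_1(\zeta_M)^+$, for $t\neq\infty$ and $t^M\neq1$. They have rank $d$, multiplier $\epsilon^{1-d}$ and Hodge--Tate numbers $0,\dots,d-1$. The geometric monodromy is regular unipotent at $t=\infty$ and a transvection at $t^M=1$. The system $\mathcal V_t$ has good reduction where $t$ is integral and $M(t^M-1)$ is a unit, and $\mathcal V_0$ is potentially a sum of characters.

There are also a prime $\lambda\mid\ell$ of the coefficient field, a prime $\lambda'$ above a large completely split prime $\ell'$, and a symplectic representation $\Ind\,\theta$. Here $\theta$ is an $\ell'$-adic character of a cyclic CM field, crystalline above $\ell'$. The representation $\Ind\,\theta$ has weights $0,\dots,d-1$, is unramified at $\ell_0$, and is residually irreducible over $F_2(\zeta_{\ell'})$. The curve $\mathcal T$ over $F_2$ which classifies $t$ together with symplectic isomorphisms
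$$\bar{\mathcal V}_{t,\lambda}\simeq\bar R'_\ell,\qquad\bar{\mathcal V}_{t,\lambda'}\simeq\Ind\,\bar\theta$$
is geometrically irreducible and has points at all real places. It has points over unramified extensions above $\ell_0$. It also has them above $\ell'$, near $t=0$, because there inertia acts on both $\bar{\mathcal V}_{0,\lambda'}$ and $\Ind\,\bar\theta$ by $\bigoplus_{i<d}\bar\epsilon^{-i}$.

We want a point of $\mathcal T$ all of whose conjugates satisfy the following conditions.
\begin{itemize}
\item At the real places they are real.
\item Above $\ell_0\ell'$ they are defined over an unramified extension, and $t$ has good reduction.
\item Above finitely many large auxiliary primes they are defined over the completion of $F_2$, and $t$ has good reduction.
\item Above $w_1$ we have $1<|t|\leq B$. Above $w_2$ we have $B^{-1}\leq|t^M-1|<1$.
\item Above $\ell M$ and at the remaining bad places of $\mathcal T$, $t$ is close to $0$.
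\item At all other places $t$ is integral and $t^M-1$ is a unit.
\end{itemize}
Here $B$ is a large parameter, and the two strict inequalities are replaced by fixed closed ones. Rumely's Fekete--Szeg\H{o} theorem with local rationality \cite[Theorem 0.3]{Rum} applies to adelic sets made of real arcs, of affinoid domains, and of their points in a given finite extension. It produces such a point provided the global Green's matrix of the set, relative to the cusps of $\mathcal T$, is negative definite. All our local sets have positive capacity. As $B\to\infty$ the set at $w_1$ approaches every cusp above $t=\infty$, and the set at $w_2$ approaches every cusp above $t^M=1$. So the diagonal entries tend to $-\infty$, while the other entries are nonnegative and do not increase. Hence the point exists.

Let $F'$ be the Galois closure over $F$ of its field of definition, and let $\mathcal V=\mathcal V_t$. The field $F'$ is totally real and unramified at $\ell_0\ell'$. By Chebotarev's theorem the auxiliary primes can be chosen so that $F'/F_2$ is disjoint from any given finite extension. We do this so that the three residual irreducibility conditions persist.

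Above $w_1$ and $w_2$, inertia acts on $\mathcal V_\lambda$ through nonzero powers of the geometric monodromy. At the other places not dividing $\ell$ it acts through a finite group; near $t=0$ this follows from local constancy \cite{Kis}. Thus $\mathcal V_\lambda$ and $R'_\ell$ have conjugate monodromy operators everywhere away from $\ell$. Above $\ell$, the representation $\mathcal V_\lambda$ is crystalline and arbitrarily close to $\mathcal V_{0,\lambda}$. The generic fiber of the crystalline lifting ring is smooth, so the two lie on the same component. Hence $\mathcal V_\lambda$ is potentially diagonalizable.

\emph{Step 3: the chain of congruences.} Choose a prime $p_1$ which splits completely in $E'(\zeta_{\ell_0\ell\ell'})$ and in the fields cut out by $\bar R_{\ell_0}$, $\bar R'_\ell$ and $\Ind\,\bar\theta$. Put $S_u=\{\ell_0,\ell'\}$ and $S_r=\{\ell,p_1\}$. Let $s$ be either trivial or the restriction to $F'$ of the compatible system of a representation $\Pi$ as in the proposition. It is Fontaine--Laffaille at $\ell_0$ and $\ell'$, and potentially crystalline at $\ell$.

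The integer $p_1^N+1$ is prime to $\ell_0\ell\ell'$. So a decomposition group at $p_1$ acts absolutely irreducibly on each of the three reductions of $s$. It acts trivially on $\bar R_{\ell_0}$, $\bar R'_\ell$ and $\Ind\,\bar\theta$. It follows that the three residual tensor products are irreducible over the respective cyclotomic extensions of $F'$. All tensor products below are regular, by the choice of $c$.

The representation $\Ind\,\theta\otimes s$ is automorphic by cyclic base change and induction. By (a) at $\ell'$, so is $\mathcal V\otimes s$.

Over a suitable solvable CM extension of $F'$, \cite[Theorem 4.3.1]{BLGGT} gives a potentially diagonalizable lift $R''$ of $\bar R'_\ell$ whose Hodge--Tate numbers are spaced by $D$, and which lies on the components of $\mathcal V_\lambda$ away from $\ell$. It is pure by \cite[Theorem 5.5.1]{BLGGT}, so it has the same monodromy operators as $\mathcal V_\lambda$. Apply Lemma \ref{harris} to the pair $(\mathcal V_\lambda,R'')$ and then to the pair $(R'',R'_\ell)$. This shows that $R'\otimes s$ is automorphic.

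By (a) at $\ell_0$, $R\otimes s$ is automorphic over $F'$. It descends to $F_0$ because $F'/F_0$ is solvable. Removing the induction from $E_0$ and the twist gives the proposition.
\end{proof}

\begin{thebibliography}{BLGGT}
\addcontentsline{toc}{section}{References}

\bibitem[ADP]{ADP} S. Arias-de-Reyna, L. Dieulefait and J. P\'erez, \emph{Automorphy of $\GL_2\otimes\GL_n$ in the self-dual case}, preprint.

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud., 120 (1989).

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math., 179 (2014), 501-609.

\bibitem[BLGHT]{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS, 47 (2011), 29-98.

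\bibitem[BG]{BG} R. Bellovin and T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory, 13 (2019), 333-378.

\bibitem[BD]{BD} R. Bezrukavnikov and T. Deshpande, \emph{Vanishing sheaves and the geometric Whittaker model}, arXiv:2310.14834.

\bibitem[BCG]{BCG} G. Boxer, F. Calegari and T. Gee, \emph{Cuspidal cohomology classes for $\GL_n(\Z)$}, J. Amer. Math. Soc., 38 (2025).

\bibitem[BK00]{BK00} A. Braverman and D. Kazhdan, \emph{$\gamma$-functions of representations and lifting}, Geom. Funct. Anal., Special Volume (2000), Part I, 237-278.

\bibitem[Che]{Che} T.-H. Chen, \emph{On a conjecture of Braverman--Kazhdan}, J. Amer. Math. Soc., 35 (2022).

\bibitem[CN]{CN} S. Cheng and B. C. Ng\^o, \emph{On a conjecture of Braverman and Kazhdan}, Int. Math. Res. Not. (2018).

\bibitem[YC]{YC} Y. Cheng, \emph{Rankin--Selberg integrals for $\SO_{2n+1}\times\GL_r$ attached to newforms and oldforms}, arXiv:2106.12267.

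\bibitem[CKPSS]{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IHES, 99 (2004), 163-233.

\bibitem[CPS]{CPS} J. Cogdell and I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IHES, 79 (1994), 157-214.

\bibitem[HC]{HC} Harish-Chandra, \emph{Automorphic forms on semisimple Lie groups}, Lecture Notes in Math., 62 (1968).

\bibitem[HY]{HY} C.-H. Hsu and H. Yao, \emph{Schwartz spaces on $L$-monoids: non-Archimedean}, arXiv:2607.28507.

\bibitem[JS]{JS} D. Jiang and D. Soudry, \emph{Generic representations and local Langlands reciprocity law for $p$-adic $\SO_{2n+1}$}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004, 457-519.

\bibitem[Kap]{Kap} E. Kaplan, \emph{Complementary results on the Rankin--Selberg gamma factors of classical groups}, J. Number Theory, 146 (2015), 390-447.

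\bibitem[Kis]{Kis} M. Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z., 230 (1999), 569-593.

\bibitem[L14]{L14} L. Lafforgue, \emph{Noyaux du transfert automorphe de Langlands et formules de Poisson non lin\'eaires}, Jpn. J. Math., 9 (2014), 1-68.

\bibitem[LN]{LN} Z. Luo and B. C. Ng\^o, \emph{Nonabelian Fourier kernels on $\mathrm{SL}_2$ and $\GL_2$}, arXiv:2409.14696.

\bibitem[PT]{PT} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math., 151 (2015), 207-229.

\bibitem[Rud]{Rud} W. Rudin, \emph{Fourier analysis on groups}, Interscience, 1962.

\bibitem[Rum]{Rum} R. Rumely, \emph{Capacity theory with local rationality: the strong Fekete--Szeg\H{o} theorem on curves}, Math. Surveys Monogr., 193 (2013).

\bibitem[Sou]{Sou} D. Soudry, \emph{Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$: local theory}, Mem. Amer. Math. Soc., 500 (1993).

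\bibitem[TV]{TV} P. Trombi and V. S. Varadarajan, \emph{Asymptotic behaviour of eigenfunctions on a semisimple Lie group: the discrete spectrum}, Acta Math., 129 (1972), 237-280.

\bibitem[Wal]{Wal} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\end{thebibliography}
\end{document}
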